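\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathsf d}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[A Massive Piston without Velocity Cutoff]{Hydrodynamic Limit for a Massive Piston without Velocity Cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive from Newton's laws the hydrodynamic equations for a piston of mass $M$ in an ideal gas of $N$ particles, for any $1\ll M\ll N$ and for a residual set of continuous initial densities. Arbitrarily slow and fast particles are allowed, and the number of recollisions is not restricted. The limit holds for all times in an infinite cylinder. In a finite cylinder it holds for a positive time, which tends to infinity as the density approaches a mechanical equilibrium. For generic data, this removes the velocity cutoff and the restriction to two collisions per particle from the theorem of Chernov, Lebowitz and Sinai. The main tool is an inequality, obtained by decomposing the energy flux at the piston along particle paths, which shows that an oscillating piston heats the gas.
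\end{abstract}

\maketitle

\section{Introduction}

We study an ideal gas in $\Omega=(-\ell,\ell)$, $0<\ell\le\infty$, divided in two by a piston of mass $M$. The particles have unit mass, do not interact with each other, and are reflected by the walls $x=\pm\ell$. When a particle of velocity $v$ meets the piston, of velocity $W$, the velocities become
\[
v'=v-2\theta(v-W),\qquad W'=W+2(1-\theta)(v-W),\qquad \theta=\frac M{M+1}.
\]
This is a billiard in a convex polyhedron. It is defined for almost every initial state and preserves Lebesgue measure (see \cite{sinai} for the finiteness of the number of collisions).

Initially the particles $z_i=(x_i,v_i)$ form a Poisson process of intensity $Nf_0$ on $\Omega\times\R$, and we let $N\to\infty$ with
\begin{equation}\label{eq:mass}
M=M_N\to\infty,\qquad M_N/N\to0.
\end{equation}
The position and velocity of the piston are denoted by $X_N,W_N$, and $\mu_N(t)=N^{-1}\sum_i\delta_{z_i(t)}$. We assume throughout that $(X_N(0),W_N(0))$ is independent of the gas, tends to $(0,0)$ in probability, and has a density bounded by $e^{o(N)}$. For instance, it may be uniform in a square of side $e^{-\sqrt N}$.

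Following Lebowitz, Piasecki and Sinai \cite{LPS} and Chernov, Lebowitz and Sinai \cite{CLS1,CLS2}, one expects $(X_N,\mu_N)$ to converge to a pair $(X,f)$ such that
\begin{equation}\label{eq:transport}
\begin{aligned}
&\partial_tf+v\partial_xf=0\quad\text{for }x\neq X(t),\qquad f(0)=f_0,\quad X(0)=0,\\
&f(t,\pm\ell,v)=f(t,\pm\ell,-v),\qquad \gamma_\pm(t,v)=\gamma_\pm(t,2W(t)-v).
\end{aligned}
\end{equation}
Here $W=X'$, and $\gamma_-,\gamma_+$ are the left and right traces of $f$ on the piston. The piston has no inertia in the limit, and its velocity is fixed by the balance of pressures
\begin{equation}\label{eq:balance}
P_-:=2\int(v-W)_+^2\gamma_-\,dv\;=\;2\int(W-v)_+^2\gamma_+\,dv=:P_+\quad\text{for a.e. }t.
\end{equation}
By a \emph{solution} on $[0,T]$ we mean a Lipschitz curve $X\colon[0,T]\to\Omega$ and a bounded $f\geq0$, weakly continuous in time, which satisfy \eqref{eq:transport}--\eqref{eq:balance}. The traces are those of Green's formula
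\begin{equation}\label{eq:green}
(\partial_t+v\partial_x)\big(f\one_{\pm(x-X(t))>0}\big)=\pm(v-W)\gamma_\pm\,\delta_{x=X(t)},
\end{equation}
and similarly at the walls.

Convergence is proved in \cite[Theorem 1.2]{CLS2} for $M\sim N^{2/3}$ and for piecewise smooth, nearly symmetric densities with a \emph{velocity cutoff}: $f_0$ vanishes unless $0<v_{\min}<|v|<v_{\max}<\infty$. It holds up to a time close to $4\ell/v_{\max}$, during which no particle meets the piston more than twice. Later times are left there as an open problem; see \cite{CL,CCL} for simulations and a stability analysis. The cutoff is essential to that proof. Without it, a slow particle can bounce on the piston any number of times in a short interval, so there is no initial period free of recollisions. A cutoff is also imposed in Chernov's study of the infinite cylinder \cite{chernov}. The Ornstein--Uhlenbeck limits of \cite{holley,DGL} need none, but they concern times of order $M/N$, which vanish in the present scaling.

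We remove the cutoff for generic densities. Let $\jb z=(1+|z|^2)^{1/2}$ and $\|f\|=\|\jb z^5f\|_{L^\infty}$. Let $\B$ be the set of $f\ge0$ on $\Omega\times\R$ such that $\jb z^5f$ vanishes at infinity and is continuous up to the boundary on each side of $x=0$. This is a complete separable metric space. We compare measures and evolutions by
\begin{align*}
\dd(\mu,\tilde\mu)&=\sup\Big\{\int\varphi\jb z^2\,d(\mu-\tilde\mu):\ |\varphi|\le1,\ \mathrm{Lip}\,\varphi\le1\Big\},\\
\dist_T\big((X,\mu),(\tilde X,\tilde\mu)\big)&=\sup_{[0,T]}\big(|X-\tilde X|+\dd(\mu,\tilde\mu)\big)+\int_0^T\min(|W-\tilde W|,1)\,dt.
\end{align*}
Convergence for $\dd$ is weak convergence together with convergence of second moments. For $\ell<\infty$, a \emph{mechanical equilibrium} is a density $m(x,v)=m_\pm(v)$ for $\pm x>0$, where $m_\pm\geq 0$ are even $C^1$ functions vanishing at infinity, with
\[
|m_\pm'(v)|\le C\jb v^{-7},\qquad \int v^2m_-\,dv=\int v^2m_+\,dv>0.
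\]
Two Maxwellians with equal pressures and arbitrary temperatures are an example.

\begin{theorem}\label{t:main}
There is a residual set $\mathcal R\subset\B$, and for each $f_0\in\mathcal R$ a time $T_*(f_0)\in(0,\infty]$, with the following property. For every $T<T_*(f_0)$, problem \eqref{eq:transport}--\eqref{eq:balance} has exactly one solution $(X,f)$ on $[0,T]$, and for all masses satisfying \eqref{eq:mass},
\[
\dist_T\big((X_N,\mu_N),(X,f)\big)\to0\quad\text{in probability.}
\]
Moreover:
\begin{enumerate}
\item[(i)] If $\ell=\infty$, then $T_*(f_0)=\infty$.
\item[(ii)] If $\ell<\infty$ and $m$ is a mechanical equilibrium, there are $c_0,\e_0>0$ such that $T_*(f_0)\ge c_0\log(1/\e)$ whenever $\|f_0-m\|<\e\le\e_0$.
\end{enumerate}
\end{theorem}

\begin{remark}
A generic element of $\B$ is positive everywhere, so both bounds in the cutoff fail for it. We do not prove that the exceptional set is empty, nor that $T_*=\infty$ in a finite cylinder. Unlike \cite{CLS2}, we obtain no rate, and $W_N$ is only shown to converge in measure.
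\end{remark}

Theorem~\ref{t:main} rests on a stability result for an explicit class of solutions. A density is \emph{tame} if it is a finite sum $\sum\varphi_j\one_{A_j}$, where the $A_j$ are bounded convex polygons and the $\varphi_j\ge0$ are Lipschitz. It is a \emph{step function} if the $\varphi_j$ are constant. A solution $(X,g)$ is \emph{polygonal} if $g_0=g(0)$ is tame, $X$ is piecewise affine with finitely many pieces, and $P_\pm$ is bounded below by a positive constant. Set $H(f)=\int(f\log f-f)\,dz$.

\begin{theorem}\label{t:stab}
Let $(X,g)$ be a polygonal solution on $[0,T]$. For every $\alpha>0$ there is $\kappa>0$ such that, if $f_0\ge0$, $\|f_0\|<\infty$ and
\begin{equation}\label{eq:close}
\dd(f_0,g_0)<\kappa,\qquad H(f_0)<H(g_0)+\kappa,\qquad\|f_0\|_{L^2}<\|g_0\|_{L^2}+\kappa,
\end{equation}
then:
\begin{enumerate}
\item[(a)] $\mathbb P\big(\dist_T((X_N,\mu_N),(X,g))>\alpha\big)\to0$ for all masses satisfying \eqref{eq:mass};
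\item[(b)] every solution on $[0,T]$ with datum $f_0$ is within distance $\alpha$ of $(X,g)$.
\end{enumerate}
\end{theorem}

\begin{remark}
One may take $f_0=g_0$. Thus the hydrodynamic limit holds at every polygonal solution, in a finite or infinite cylinder, with no condition on slow particles or on the number of recollisions.
\end{remark}

The proof of Theorem~\ref{t:stab} does not follow the repeated bounces of slow particles, but uses their sign: all collisions with the piston push a given particle in the same direction. Its energy gain can therefore be bounded below in terms of its first collision. Summing over particles, we find that a deviation of the piston from uniform motion would heat the gas, which conservation of energy forbids. This is a quantitative form of Fermi's observation that head-on collisions are the more frequent ones \cite{fermi}. First collisions have an explicit compensator, as for the fresh particles of \cite{holley,DGL}, so the estimate fails only with exponentially small probability. Liouville's theorem then allows us to iterate it, in the spirit of the relative entropy method \cite{yau}.

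To obtain Theorem~\ref{t:main} we show that polygonal solutions have dense initial data. They are built by a scheme reminiscent of front tracking \cite{dafermos}, whose termination follows from a maximum principle for $W$. The conclusion is a category argument of the kind introduced by Orlicz for differential equations \cite{orlicz}.

Section~\ref{s:main} deduces Theorem~\ref{t:main} from Theorem~\ref{t:stab}. The latter is proved in Section~\ref{s:stab}.

\section{Proof of Theorem \ref{t:main}}\label{s:main}

We begin with two lemmas which are also used in Section~\ref{s:stab}. The first concerns particles reflected by the rule $v\mapsto2W-v$ on a prescribed curve. It is an elementary counterpart, for straight characteristics, of the finite intersection property and flux formula of Contreras Hip, Lamy and Marconi \cite{CLM}.

\begin{lemma}\label{l:flow}
Let $X\colon[0,T]\to\Omega$ be $K$-Lipschitz, with $X(0)=0$, at distance at least $B\in(0,\infty]$ from the walls. Almost every trajectory has finitely many collisions, all transversal, and the flow $\Phi_t$ is a measure preserving bijection modulo null sets. For $\psi\geq0$,
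\begin{equation}\label{eq:flux}
\int\sum_k\psi(t_k(z),v_k(z))\,dz=\iint\psi(t,v)(v-W(t))_+\,dv\,dt,
\end{equation}
where $t_k,v_k$ are the times and incoming velocities of the collisions with the piston from the left. The symmetric formula holds on the right. Along trajectories,
\begin{equation}\label{eq:speed}
|v(t)|\le(|v(s)|+3K)e^{KT/B}\qquad\text{for all }s,t\in[0,T].
\end{equation}
For bounded $f_0$, the only bounded solution of \eqref{eq:transport} is $f(t)=f_0\circ\Phi_t^{-1}$.
\end{lemma}

\begin{proof}
A collision changes the speed by at most $2K$. A particle leaving the piston with speed $|v|>K$ must visit a wall before it returns. This takes a time $\tau\ge2B/|v|$, so the next collision multiplies its speed by at most $1+K\tau/B$. Starting from the last time at which the speed is at most $K$, or from time $s$ if there is none, we obtain \eqref{eq:speed} for $s<t$. The case $s>t$ follows by time reversal.

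For fixed $v$, the area formula gives
\[
\int_\R\ \sum_{t:\,x+vt=X(t)}\psi(t,v)\,dx=\int_0^T\psi(t,v)|v-W(t)|\,dt.
\]
Hence almost every line meets the graph of $X$ finitely often, and only where $W$ exists and differs from $v$. Moreover, free flight from one boundary point to the next is a measure preserving bijection, if we use $|v-W|\,dt\,dv$ on the piston, $|v|\,dt\,dv$ on the walls, and $dx\,dv$ at $t=0,T$. Reflections preserve these measures as well.

The $k$-th collisions of the trajectories with $|v(0)|\le R$ form, for $k=1,2,\dots$, disjoint sets. By \eqref{eq:speed} they lie in a fixed set of finite measure. So the number of collisions is integrable over $\{|v(0)|\le R\}$. By the same argument backward in time, almost every collision and almost every point at time $t$ belong to a trajectory issued from $t=0$. This proves the assertions on $\Phi_t$ and \eqref{eq:flux}. Finally, a solution of \eqref{eq:transport} is constant on almost every free segment, its traces are these constants, and the boundary conditions identify the constants on consecutive segments.
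\end{proof}

If $12KT<\ell$, we can take $B=\ell-KT$, and the exponential in \eqref{eq:speed} is less than $2$.

Suppose that $X$ is affine on some time interval. In the coordinates $(x-vt,v)$ each reflection is then a fixed affine map, and the possible sequences of reflections are selected by affine inequalities. Finitely many sequences occur for bounded velocities. Thus, if $f$ is tame at the start of the interval, we have on the two sides of the piston
\begin{equation}\label{eq:unfold}
f(t,x,v)=\phi_\pm(x-vt,v)
\end{equation}
with tame $\phi_\pm$. The same is true for step functions. In particular, piecewise affine curves preserve both classes.

\begin{lemma}\label{l:tame}
Let $g$ be tame, $X_0\in\Omega$ and $c\in\R$. For $\xi,w>0$ and $s\geq0$ set
\[
g_\pm(\xi,w)=g(X_0\pm\xi,c\mp w),\qquad p_\pm(s)=\int_0^\infty w^2g_\pm(ws,w)\,dw,
\]
where $g_\pm(0,w)$ is the one-sided limit. For all small $s,D\geq0$,
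\begin{equation}\label{eq:osc}
\int_0^\infty\osc_{\xi\ge0,\ |\xi-ws|\le D}g_\pm(\xi,w)\,dw\le CD,\qquad|p_\pm(s)-p_\pm(0)|\le Cs.
\end{equation}
\end{lemma}

\begin{proof}
In a thin strip $0<\xi<r$, the discontinuities of $g_\pm$ lie on finitely many lines $w=w_j+k_j\xi$. The segment $\{|\xi-ws|\le D\}\times\{w\}$ meets such a line only if $|w(1-k_js)-w_j|\le|k_j|D$. For small $s$, these $w$ form a set of measure $O(D)$. On the other segments $g_\pm$ is uniformly Lipschitz. This gives the first bound, and its case $s=0$ gives the second.
\end{proof}

Given a step function $f_0$ and a piecewise affine $X$ on $[0,t]$, let $f$ solve \eqref{eq:transport}. The force which the piston would feel on continuing with velocity $c$ is
\[
F_t(c)=2\int(v-c)_+^2f(t,X(t)-,v)\,dv-2\int(c-v)_+^2f(t,X(t)+,v)\,dv.
\]
It is continuous and nonincreasing in $c$.

Let $K\colon[0,T]\to(0,\infty)$ be nondecreasing, with $12K(T)T<\ell$. We say that $f_0$ is \emph{$K$-confined} if
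\[
F_t(K(t))\le0\le F_t(-K(t))
\]
for every $t\le T$ and every piecewise affine $X$ on $[0,t]$ with $X(0)=0$ and $|W(s)|\le K(s)$. Let $\mathcal O_T$ be the set of $f\in\B$ for which there is such a $K$, and an $\e>0$, such that all step functions $f_0$ with $\|f_0-f\|<\e$ are $K$-confined. The sets $\mathcal O_T$ are open and decrease with $T$.

\begin{lemma}\label{l:confined}
If $\ell=\infty$, each $\mathcal O_T$ is dense in $\B$. If $\ell<\infty$, then $\bigcup_{T>0}\mathcal O_T$ is dense, and for each mechanical equilibrium $m$ there are $c_0,\e_0>0$ such that $\|f-m\|<\e\le\e_0$ implies $f\in\mathcal O_{c_0\log(1/\e)}$.
\end{lemma}

\begin{proof}
Take $f'\in\B$ vanishing for $|v|\ge K$, where $K$ is a constant. Such functions are dense. Take any $T$ with $12KT<\ell$, and set $f=f'+a\zeta(x)\chi(v)$. Here $a>0$ is as small as we wish, $\zeta,\chi\ge0$ are continuous with compact support, $\zeta=1$ on $|x|\le5KT$, and $\chi\not\equiv0$ is even and supported in $2K\le|v|\le3K$. We claim that $f\in\mathcal O_T$.

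Consider a particle just left of the piston at time $t$, with velocity $v>K$ and initial state $z_0=(x_0,v_0)$. If it has never met the piston, then $|v_0|=v$, and if also $v\le3K$, then $|x_0|\le5KT$. If it has met the piston, it has since made a round trip to the wall. Then $v>12K$, and $|v_0|>3K$ by \eqref{eq:speed}. In all cases $f(z_0)=a\chi(v)$. So if $\|f_0-f\|<\e$, the left trace of the transport of $f_0$ equals $a\chi(v)+O(\e\jb v^{-5})$ for $v>K$. The same holds on the right for $v<-K$. Discarding the other velocities on the right, we get
\[
F_t(K)\le2a\int_K^\infty\big((v-K)^2-(v+K)^2\big)\chi(v)\,dv+C\e<0
\]
for small $\e$. Symmetrically $F_t(-K)>0$. This proves both density statements.

Now let $\|f_0-m\|<\e$ and $K(t)=A\e e^{\omega t}$, with $A\geq1$, $K(T)\le1$ and $12K(T)T<\ell$. Fix $t$ and write $K=K(t)$. Consider a particle just left of the piston at time $t$, with velocity $v>12K$. By \eqref{eq:speed} its speed has always been in $[v/4,3v]$. Its $k$-th most recent collision with the piston therefore occurred before time $t-k\ell/(3v)$, and
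\[
\big||v_0|-v\big|\le2K\sum_{k\ge1}e^{-\omega k\ell/(3v)}\le\frac{6Kv}{\omega\ell}.
\]
Hence the left trace differs from $m_-(v)$ by at most $C(\e+K/\omega)\jb v^{-5}$. The right side is symmetric, and the velocities $|v|\le12K$ contribute $O(K^3)$ to $F_t(\pm K)$.

The force computed with the traces $m_\pm$ is nonincreasing, vanishes at $c=0$, and has a negative derivative there. Consequently
\[
\pm F_t(\pm K)\le-\beta K+CK\big(A^{-1}+\omega^{-1}+K^2\big),
\]
with $\beta,C>0$ depending only on $m$ and $\ell$. Fix $A,\omega$ large and take $T=(2\omega)^{-1}\log(1/\e)$. Then $K(T)=A\sqrt\e$, and for small $\e$ all the requirements are met.
\end{proof}

\begin{proposition}\label{p:dense}
Let $f_0$ be a $K$-confined step function. There are polygonal solutions $(X,g)$ on $[0,T]$ with $|W|\le K(T)$ and with $\|g_0-f_0\|$ arbitrarily small.
\end{proposition}

\begin{proof}
Fix $\eta>0$. We first construct a curve along which the force is $O(\eta)$. Start from $t_0=0$. If $X$ is defined on $[0,t_k]$, let $c_k$ be the unique root of
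\[
F_{t_k}(c_k)=\eta c_k.
\]
Confinement gives $|c_k|\le K(t_k)$. Continue $X$ with slope $c_k$ until
\[
t_{k+1}=\inf\big(\{t\in(t_k,T]:|F_t(c_k)-\eta c_k|>\eta\}\cup\{T\}\big).
\]
By Lemma~\ref{l:tame}, $t\mapsto F_t(c_k)$ is right continuous along this line. So $t_{k+1}>t_k$, and
\begin{equation}\label{eq:reset}
|F_{t_{k+1}}(c_k)-F_{t_k}(c_k)|\ge\eta\qquad\text{if }t_{k+1}<T.
\end{equation}

We claim that $T$ is reached in finitely many steps. Otherwise $t_k\uparrow t_*\le T$. Let $a=\liminf c_k$ and $b=\limsup c_k$. The densities $f(t)$, $t<t_*$, are uniformly bounded and have uniformly bounded support. Given $b'>b$, choose $j$ so large that $c_k<b'$ for $k\ge j$, and that no particle can travel from a wall to the piston during $(t_j,t_*)$. For $t\in(t_j,t_*)$ and a.e. $v>b'$,
\[
f(t,X(t)-,v)=f\big(t_j,(X(t)-v(t-t_j))-,v\big).
\]
The point $X(t)-v(t-t_j)$ is monotone in $t$, and $f(t_j)$ is a step function. So the right-hand side has a limit as $t\uparrow t_*$. It follows that $f(t,X(t)-,\cdot)$ converges in $L^1(b,\infty)$ to some $\bar\gamma_-$. Likewise $f(t,X(t)+,\cdot)$ converges in $L^1(-\infty,a)$ to some $\bar\gamma_+$. The function
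\[
G(c)=2\int_b^\infty(v-c)^2\bar\gamma_-\,dv-2\int_{-\infty}^a(c-v)^2\bar\gamma_+\,dv
\]
is nonincreasing on $[a,b]$. Pass to the limit in $\eta c_k=F_{t_k}(c_k)$ along a subsequence with $c_k\to b$, discarding the velocities $v>a$ on the right. This gives $\eta b\le G(b)$. Symmetrically $\eta a\ge G(a)$, and so
\[
\eta b\le G(b)\le G(a)\le\eta a.
\]
Thus $a=b$. But then both forces in \eqref{eq:reset} converge to $G(b)$, a contradiction.

We now have a piecewise affine $X$ on $[0,T]$. Write $K=K(T)$. The force $F=P_--P_+$ along $X$ satisfies $|F|\le(1+K)\eta$. By \eqref{eq:unfold}, $F$ is a finite sum of integrals of quadratic polynomials in $v$, over intervals whose endpoints are piecewise rational in $t$. Being bounded and piecewise rational, $F$ is piecewise Lipschitz.

It remains to cancel $F$. The map $t\mapsto X(t)-vt$ is bi-Lipschitz for $4K\le|v|\le5K$. For $t\in[0,T]$ and $\mp v\in[4K,5K]$ set
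\[
k_\pm(X(t)-vt,v)=\frac{\eta+\max(\pm F(t),0)}{2\int_{4K}^{5K}(v'\pm W(t))^2\,dv'},
\]
and let $k_\pm=0$ elsewhere. These densities are tame, and $\|k_\pm\|\le C(K,T)\eta$. Their particles leave the piston with speed in $[2K,7K]$ and stay in $|x|\le8KT<\ell$, so they have exactly one collision. Hence $k_\pm$ adds $\eta+\max(\pm F,0)$ to $P_\pm$. For fixed $X$ the problem \eqref{eq:transport} is linear, and $g_0=f_0+k_-+k_+$ yields $P_-=P_+\ge\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Fix $T$ and $\bar f\in\mathcal O_T$, with associated $K$ and $\e$. Let $U\subset\B$ be the open ball of radius $\e/2$ around $\bar f$. Let $\mathcal P$ be the set of polygonal solutions on $[0,T]$ with $|W|\le K(T)$ and $\|g_0\|\le\|\bar f\|+\e$. Let $U_n$ be the set of $f_0\in U$ which satisfy \eqref{eq:close} for some element of $\mathcal P$, with the $\kappa$ that corresponds to $\alpha=1/n$. The quantities in \eqref{eq:close} are continuous under a.e. convergence dominated by $C\jb z^{-5}$. In particular $U_n$ is open.

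To see that $U_n$ is dense in $U$, take $f\in U$ and a small $\beta>0$. Approximating $f$ by a step function and using Proposition~\ref{p:dense}, we find $(X,g)\in\mathcal P$ with $\|g_0-f\|<\beta$. Choose continuous, compactly supported $\varphi_j\ge0$ converging to $g_0$ a.e. Let $f_j$ be the median of $f-\beta\jb z^{-5}$, $\varphi_j$ and $f+\beta\jb z^{-5}$. Then $f_j\in\B$, $\|f_j-f\|\le\beta$ and $f_j\to g_0$ a.e. Hence $f_j\in U_n$ for large $j$.

Let $f_0\in\bigcap_nU_n$, with corresponding $(X^n,g^n)\in\mathcal P$. By Theorem~\ref{t:stab}(a), the particle system is, with probability tending to one, within $1/n$ of $(X^n,g^n)$ and within $1/k$ of $(X^k,g^k)$. So this sequence is Cauchy for $\dist_T$. As $|W^n|\le K(T)$, it has a limit $(X,f)$ with $W^n\to W$ in $L^1$, and the particle system converges to $(X,f)$ in probability. Moreover $f(0)=f_0$.

By \eqref{eq:speed}, $g^n$ and its traces are bounded by $C\jb v^{-5}$, uniformly in $n$. Take weak-$*$ limits of the traces along a subsequence. The strong convergence of $W^n$ lets us pass to the limit in \eqref{eq:green}, in the conditions at the walls, in \eqref{eq:balance}, and in the reflection law written as
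\[
\iint\gamma^n_\pm(t,v)\big(\psi(t,v)-\psi(t,2W^n(t)-v)\big)\,dv\,dt=0,\qquad\psi\in C_c^\infty.
\]
Thus $(X,f)$ is a solution. It is unique by Theorem~\ref{t:stab}(b).

Since $\B$ is separable, existence, uniqueness and convergence on $[0,T]$ hold for all $f_0\in\mathcal O_T$ outside a meager set. Remove these meager sets, for all rational $T>0$, from $\bigcup_T\mathcal O_T$ if $\ell<\infty$, and from $\bigcap_T\mathcal O_T$ if $\ell=\infty$. Call the remaining set $\mathcal R$, and put $T_*(f_0)=\sup\{T:f_0\in\mathcal O_T\}$. Lemma~\ref{l:confined} shows that $\mathcal R$ is residual and gives (i) and (ii).
\end{proof}

\section{Proof of the Stability Theorem}\label{s:stab}

Throughout this section $(X,g)$ is a polygonal solution on $[0,T]$. By Lemma~\ref{l:flow}, $H_0=H(g(t))$ and $\|g(t)\|_{L^2}$ do not depend on $t$.

We prove (a) and (b) together. A \emph{system} is one of the following:
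\begin{itemize}
\item a trajectory of the particle dynamics, in which case $\pi$ gives weight $1/N$ to each particle and $\rho=M/N$;
\item a solution with $\|f_0\|<\infty$, in which case $\pi=f_0\,dz$ is a measure on the trajectories of Lemma~\ref{l:flow}, $\rho=0$ and $\theta=1$.
\end{itemize}
We write $\tilde X,\tilde W$ for its piston and $\tilde\mu(t)$ for the distribution of its gas. Given $c\in\R$ and $s<t$, let $\Delta$ be the sum of the jumps of $(v-c)^2$ at the collisions of a particle with the piston during $(s,t]$. Every system satisfies
\begin{equation}\label{eq:energy}
\int\Delta\,d\pi+\rho(\tilde W(t)-c)^2=\rho(\tilde W(s)-c)^2.
\end{equation}
For particles this is conservation of energy and momentum. For a solution, each jump equals $-4(\tilde W-c)(v-\tilde W)$, and \eqref{eq:flux} gives $\int\Delta\,d\pi=-2\int_s^t(\tilde W-c)(P_--P_+)=0$.

We measure the deviation of a system from $(X,g)$ by
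\begin{align*}
\delta(t)&=|\tilde X(t)-X(t)|+\dd(\tilde\mu(t),g(t))+\rho(1+\tilde W(t)^2)+1-\theta,\\
\mathcal D(s,t)&=\sup_{[s,t]}\delta+\int_s^t\min(|\tilde W-W|,1).
\end{align*}
Let
\[
\Lambda_N=\sum_{n\ge0}\frac{N^n}{n!}\,dz_1\cdots dz_n\,d\tilde X\,d\tilde W.
\]
This measure is invariant under the particle dynamics. We regard it as a measure on trajectories, which can be computed from the state at any time. Call an interval $[s,t]$ \emph{stable} if for each $\alpha>0$ there is $\kappa>0$ such that the set of systems
\[
E=\{\delta(s)\le\kappa,\ \mathcal D(s,t)>\alpha\}
\]
has two properties:
\begin{itemize}
\item under \eqref{eq:mass}, $\Lambda_N(E)\le e^{-N(H_0+\kappa)}$ for large $N$;
\item $E$ contains no solution with $\|f_0\|_{L^2}\le\|g_0\|_{L^2}+\kappa$.
\end{itemize}
Theorem~\ref{t:stab} reduces to the next two statements.

\begin{proposition}\label{p:forward}
For each $t_0\in[0,T)$ there is $h>0$ such that $[t_0,t_0+h]$ is stable.
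\end{proposition}

\begin{lemma}\label{l:left}
For each $t\in(0,T]$ and $\alpha>0$ there are $s\in(0,t)$ and $\kappa>0$ such that every system with $\delta(s)\le\kappa$ has $\mathcal D(s,t)\le\alpha$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:stab}]
The union of two adjacent stable intervals is stable. Indeed, apply the definition to the second with $\alpha/2$, obtaining $\kappa_2$, then to the first with $\min(\alpha/2,\kappa_2)$, obtaining $\kappa_1$, and take $\kappa=\min(\kappa_1,\kappa_2)/2$. In the same way, Lemma~\ref{l:left} shows that $[0,t]$ is stable if $[0,s]$ is stable for all $s<t$. With Proposition~\ref{p:forward}, it follows that $[0,T]$ is stable.

Given $\alpha$, let $\kappa$ be as in the definition, and assume \eqref{eq:close} with $\kappa/3$. Then (b) is immediate. The initial law of the particle system has density at most $e^{o(N)}e^{-N\int f_0}\prod_if_0(z_i)$ with respect to $\Lambda_N$. By the law of large numbers, with probability tending to one this density is at most $e^{N(H_0+\kappa/2)}$ and $\delta(0)\le\kappa$. Therefore
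\[
\mathbb P(\mathcal D(0,T)>\alpha)\le o(1)+e^{N(H_0+\kappa/2)}e^{-N(H_0+\kappa)}\to0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:left}]
It suffices to show that $\mathcal D(s_n,t)\to0$ for any $s_n\uparrow t$ and any sequence of systems with $\delta(s_n)\to0$. For such a sequence $\dd(\tilde\mu(s_n),g(t))\to0$. The total energies are bounded, so
\[
\int\sup_{s_n\le s\le t}|x(s)-x(s_n)|^2\,d\pi\le C(t-s_n)^2.
\]
The pressure of $g$ is positive before time $t$. Hence, for every $r>0$, $g(t)$ has positive mass within distance $r$ of $X(t)$ on each side. If the piston reached $X(t)\pm2r$, it would displace a fixed mass by at least $r$, which is impossible for large $n$. So $\tilde X$ stays within $o(1)$ of $X(t)$.

Consider the particles which meet the piston during $[s_n,t]$. At time $s_n$ each of them is either within $o(1)$ of $X(t)$, or faster than a fixed bound exceeding all speeds in the support of $g$. The integral of $\jb z^2$ over these particles is thus $o(1)$ at time $s_n$. It remains $o(1)$ up to time $t$, by \eqref{eq:energy} with $c=0$ and the displacement bound. The other particles move freely, with reflection at the walls, for a time $o(1)$. Hence $\sup_{[s_n,t]}\dd(\tilde\mu,g)\to0$. Finally, \eqref{eq:energy} also gives $\sup_{[s_n,t]}\rho\tilde W^2\to0$.
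\end{proof}

We turn to Proposition~\ref{p:forward}, and take $t_0$ as the origin of time. For small $t\geq0$ we have $X(t)=X(0)+ct$. Choose $R\ge1$ such that the support of $g(0)$ is contained in $\{|v-c|<R\}$. Define $g_\pm,p_\pm$ as in Lemma~\ref{l:tame}, from $g(0)$, $X(0)$ and $c$. For a.e. small $s$ we have $P_\pm(s)=2p_\pm(s)$. By \eqref{eq:osc} it follows that
\begin{equation}\label{eq:p}
p_-(s)=p_+(s)=:p(s)>0\qquad\text{for }s=0\text{ and for a.e. small }s>0.
\end{equation}

Let $Y$ be a Lipschitz function with $Y(0)=0$, thought of as the displacement of a piston in the frame of velocity $c$. Set
\[
\xi_w^\pm(t)=\max_{0\le s\le t}(ws\pm Y(s)).
\]
A particle approaching from the side $\pm$ with speed $w$ in this frame has met the piston by time $t$ exactly when its initial distance from it is at most $\xi_w^\pm(t)$. With a dot denoting the time derivative, define
\begin{align*}
\psi(w,\lambda)&=4w\big(\min(\lambda,3R)-w\big),\\
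J(t)&=\sum_\pm\int_0^R\!\!\int_0^t\psi(w,\dot\xi_w^\pm)\,g_\pm(\xi_w^\pm,w)\,\dot\xi_w^\pm\,ds\,dw.
\end{align*}
We will see that $J$ bounds from below, up to small errors, the energy given to the gas. The heating inequality is the following.

\begin{lemma}\label{l:heat}
Let $h>0$ be small enough, $t\le h$, and $|Y|\le h$ on $[0,t]$. Then $J(t)\ge0$ and
\[
\sup_{[0,t]}|Y|+\int_0^t\min(|\dot Y|,1)\,ds\le C\big(\sqrt{J(t)}+J(t)\big).
\]
Neither $C$ nor the threshold for $h$ depends on $Y$.
\end{lemma}

\begin{proof}
Let $q(y)=\min(y^2,|y|)$ and
\[
d_w^\pm(s)=\xi_w^\pm(s)-ws=\max_{0\le s'\le s}\big(\pm Y(s')-w(s-s')\big).
\]
This function vanishes at $s=0$, is nonincreasing in $w$, and satisfies $\pm Y\le d^\pm_w\le D:=\sup_{[0,t]}|Y|$. The open set $E_w^\pm=\{s\in(0,t):d_w^\pm>\pm Y\}$ decreases with $w$. Almost everywhere, $\dot d_w^\pm=-w$ on $E_w^\pm$ and $\dot d_w^\pm=\pm\dot Y$ off it.

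For $\lambda\ge0$ and $0<w\le R$ we have
\[
\big(\min(\lambda,3R)-w\big)\lambda\ge q(\lambda-w)+w(\lambda-w).
\]
Indeed, the left side equals $(\lambda-w)^2+w(\lambda-w)$ if $\lambda\le3R$, and is at least $2R\lambda$ otherwise. Hence $J(t)/4\ge J_1+J_2$, where
\[
J_1=\sum_\pm\iint w\,g_\pm(\xi_w^\pm,w)\,q(\dot d_w^\pm)\,ds\,dw,\qquad
J_2=\sum_\pm\iint w^2g_\pm(\xi_w^\pm,w)\,\dot d_w^\pm\,ds\,dw.
\]
Since $p(0)>0$ and $g(0)$ is tame, there are nondegenerate compact intervals $I_\pm\subset(0,R)$ such that $g_\pm$ is bounded below by a positive constant for $w\in I_\pm$ and small $\xi$. As $0\le\xi^\pm_w\le(R+1)h$, we can choose $w_\pm\in I_\pm$ such that $a_\pm=d_{w_\pm}^\pm$ satisfy
\begin{equation}\label{eq:Q}
Q:=\int_0^t\big(q(\dot a_-)+q(\dot a_+)\big)\,ds\le CJ_1.
\end{equation}
In particular $|E^\pm_{w_\pm}|\le CQ$. Constants in this proof are independent of $h$ and $Y$. Our aim is to show that $J_2\ge-ChQ$. We need three estimates.

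First,
\begin{equation}\label{eq:cavity}
\int_0^t|\dot a_-+\dot a_+|\,ds\le CQ.
\end{equation}
Indeed, $a_-+a_+$ vanishes off $E^-_{w_-}\cup E^+_{w_+}$, and so does its derivative a.e. On this union, of measure at most $CQ$, use $|y|\le1+q(y)$.

Second,
\begin{equation}\label{eq:compare}
\int_0^t|\dot d_w^\pm-\dot a_\pm|\,ds\le CQ/w\qquad\text{for }0<w\le R.
\end{equation}
To prove this, drop the superscript $\pm$, and let $w_1\le w_2$ be the numbers $w,w_\pm$ in increasing order. The function $d_{w_1}-d_{w_2}$ is nonnegative and vanishes at $0$, so its total variation is at most twice its positive variation. Its derivative vanishes a.e. off $E_{w_1}$. The left side of \eqref{eq:compare} is therefore at most
\[
2\int_{E_{w_1}}(-w_1-\dot d_{w_2})_+\,ds.
\]
If $w_1=w$, the integrand is at most $(|\dot a_\pm|-w)_+\le Rq(\dot a_\pm)/w$. If $w_1=w_\pm$, it is at most $R$, because $\dot d_w\ge-w$, and $|E_{w_1}|\le CQ$. This proves \eqref{eq:compare}.

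Third, let $A=\int_0^t(|\dot a_-|+|\dot a_+|)\,ds$. By Cauchy--Schwarz and $-a_-\le Y\le a_+$,
\begin{equation}\label{eq:A}
D\le A\le\sqrt{2hQ}+Q.
\end{equation}
If $Q\le h$, then $DA\le A^2\le9hQ$. If $Q>h$, then $DA\le hA\le3hQ$. So in both cases $DA\le9hQ$.

Now put $b_\pm(\xi,w)=g_\pm(\xi,w)-g_\pm(0,w)$, and use \eqref{eq:p} to write
\begin{align*}
J_2={}&\sum_\pm\int w^2g_\pm(0,w)\,d_w^\pm(t)\,dw
+\sum_\pm\iint w^2b_\pm(\xi_w^\pm,w)(\dot d_w^\pm-\dot a_\pm)\,ds\,dw\\
&+\sum_\pm\iint w^2\big(g_\pm(\xi_w^\pm,w)-g_\pm(ws,w)\big)\dot a_\pm\,ds\,dw
+\int_0^t\big(p(s)-p(0)\big)(\dot a_-+\dot a_+)\,ds.
\end{align*}
The first term is at least $(p_+(0)-p_-(0))Y(t)=0$. By \eqref{eq:osc}, $\int\sup_{\xi\le(R+1)h}|b_\pm|\,dw\le Ch$, so the second term is $O(hQ)$ by \eqref{eq:compare}. Since $|\xi^\pm_w-ws|\le D$, the third is $O(DA)=O(hQ)$ by \eqref{eq:osc}. The fourth is $O(hQ)$ by \eqref{eq:osc} and \eqref{eq:cavity}.

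Thus $J_2\ge-ChQ$, and for small $h$ we deduce from \eqref{eq:Q} that $Q\le CJ(t)$. The lemma follows from \eqref{eq:A} and $\int_0^t\min(|\dot Y|,1)\le A+|E^+_{w_+}|$.
\end{proof}

Fix a small $h$. Given a system, set $Y(t)=\tilde X(t)-\tilde X(0)-ct$. Let $\sigma\le h$ be the first time at which $|Y|=h$, with $\sigma=h$ if there is none. For a particle on the side $\pm$, write
\[
w(t)=\mp(v(t)-c),\qquad w_0=w(0),\qquad\xi_0=|x(0)-\tilde X(0)|.
\]
A collision with the piston at relative speed $\lambda>0$ changes $w$ into $w-2\theta\lambda$. In particular it always decreases $w$. Let $\tau$ be the time of the first such collision and $\lambda_0$ its relative speed, and put
\[
L(t)=\psi(w_0,\lambda_0)\one_{\tau\le t,\ 0<w_0\le R},\qquad
\mathcal E=\sup_{t\le\sigma}\Big|\int L(t)\,d\pi-J(t)\Big|.
\]
Let $B$ be the distance from $X(0)$ to the walls. For $h$ and $\delta(0)$ small, the piston stays within $B/2$ of $X(0)$ up to time $\sigma$. Also, a particle with $|w_0|\le R$ and $\tau\le\sigma$ meets no wall before time $\tau$.

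\begin{lemma}\label{l:det}
Along any sequence of systems with $\delta(0)\to0$ and $\mathcal E\to0$, we have $\mathcal D(0,h)\to0$.
\end{lemma}

\begin{proof}
Let $S(t)=(w(t)+|w_0|)^2\one_{\tau\le t}$, and let $\Delta(t)$ be as in \eqref{eq:energy} for the interval $(0,t]$. Note that
\begin{equation}\label{eq:vS}
|v(t)|\le|c|+|w_0|+\sqrt{S(t)}.
\end{equation}
We claim that every particle satisfies, for $t\le\sigma$,
\begin{equation}\label{eq:particle}
\Delta(t)\ge L(t)+\tfrac14S(t)-C(1-\theta)-Cw_0^2\one_{|w_0|>R}-C\int_0^tS\,ds.
\end{equation}
This is trivial if $\tau>t$, so assume that $\tau\le t$.

Suppose first that the particle has met no wall. Then $\Delta=w(t)^2-w_0^2$, and $w$ is nonincreasing. If $0<w_0\le R$, we have $w(t)\le w_0-2\theta\lambda_0$, however many recollisions occur. Therefore
\[
\Delta=S-2w_0(w(t)+w_0)\ge S+4w_0(\theta\lambda_0-w_0)\ge S+L-12R^2(1-\theta).
\]
If $w_0\le0$, then $w(t)\le w_0\le0$ and $\Delta\ge(w(t)-w_0)^2=S$. If $w_0>R$, then $\Delta\ge S/2-2w_0^2$.

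Suppose now that the particle has met a wall. Choose a smooth $u(x)$ which vanishes at the walls and equals $c$ within $B/2$ of $X(0)$. The quantity $(v-u(x))^2$ does not jump at the walls, and its jumps at the piston add up to $\Delta$. Between collisions its derivative is $O(1+v^2)$. By \eqref{eq:vS},
\[
\Delta(t)\ge\tfrac14S(t)-C(1+w_0^2)-C\int_0^tS\,ds.
\]
This is enough if $|w_0|>R$. If $|w_0|\le R$, use that the particle has travelled at least $B/2$. For small $h$, \eqref{eq:vS} gives $\int_0^t\sqrt S\ge B/4$, hence $\int_0^tS\ge B^2/(16h)\geq1$. The last term then absorbs the bounded quantities $1+w_0^2$ and $L$. This proves \eqref{eq:particle}.

Integrate \eqref{eq:particle} with respect to $\pi$. Since $\delta(0)\to0$, we have $\int w_0^2\one_{|w_0|>R}\,d\pi\to0$. By \eqref{eq:energy} and $\mathcal E\to0$, we obtain, uniformly in $t\le\sigma$,
\[
J(t)+\rho(\tilde W(t)-c)^2+\tfrac14\int S(t)\,d\pi\le o(1)+C\int_0^t\!\!\int S\,d\pi\,ds.
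\]
As $J\ge0$, Gronwall's lemma shows that the three terms on the left tend to zero uniformly. By Lemma~\ref{l:heat}, $\sup_{[0,\sigma]}|Y|\to0$. Thus $\sigma=h$ eventually, and $\int_0^h\min(|\tilde W-c|,1)\to0$.

It remains to show that $\dd(\tilde\mu(t_n),g(t_n))\to0$ whenever $t_n\to t_\infty$ in $[0,h]$. Let $\Phi$ be the flow of $X$. Fix $\beta>0$, and discard the particles for which $|w_0|>R$ or one of $|w_0|$, $\xi_0$, $|\xi_0-w_0t_\infty|$ is less than $\beta$. Their mass is $O(\beta)+o(1)$. For large $n$, a remaining particle has met the piston by time $t_n$ if and only if $\xi_0<w_0t_\infty$, both in the system and under $\Phi$. If it has not, its two trajectories coincide. If it has, the two times of first collision differ by $o(1)$. Afterwards $w=-w_0$ under $\Phi$, while $|w+w_0|=\sqrt S$ in the system.

Consequently $z(t_n)-\Phi_{t_n}(z(0))\to0$ in $\pi$-measure. Since $\Phi$ is continuous at $(t_\infty,z)$ for a.e. $z$, we conclude that $\tilde\mu(t_n)\to g(t_\infty)$ weakly. By \eqref{eq:vS} and $\sup_t\int S\,d\pi\to0$, the function $\jb z^2$ is uniformly integrable for these measures. So the convergence holds for $\dd$.
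\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:forward}]
Given $\alpha$, Lemma~\ref{l:det} provides $\kappa_0\in(0,1)$ such that $\delta(0)\le\kappa_0$ and $\mathcal E\le\kappa_0$ imply $\mathcal D(0,h)\le\alpha$. It suffices to verify the two properties in the definition of stability for
\[
E'=\{\delta(0)\le\kappa,\ \mathcal E>\kappa_0\},
\]
with some $\kappa\le\kappa_0$. Extend $g(0)$ by zero to $\R^2$, and let $\sharp$ denote translation in $x$ by $\tilde X(0)-X(0)$.

Consider first a solution, with density $\tilde f$ at the present time origin. Change variables from $\xi_0$ to the time of first collision, by $\xi_0=\xi_w^\pm(\tau)$. For a.e. $\xi_0$ the relative speed is $\lambda_0=\dot\xi^\pm_w(\tau)$, so that $J(t)=\int L(t)\,g(0)^\sharp\,dz$. Hence $\mathcal E\le12R^2\|\tilde f-g(0)^\sharp\|_{L^1}$. As $\kappa\to0$, the conditions $\delta(0)\le\kappa$ and $\|\tilde f\|_{L^2}\le\|g(0)\|_{L^2}+\kappa$ force $\tilde f\to g(0)$ strongly in $L^2$, and then in $L^1$ by tightness. Since the $L^2$ norm is conserved, $E'$ has the second property for small $\kappa$.

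For the particle dynamics, let $\eta\in(0,1)$ and $\hat g=(g(0)+\eta e^{-|z|^2})^\sharp$. Fix the state of the piston at time $0$, and let $\mathbb Q$ be the Poisson law of intensity $N\hat g$ on $\Omega\times\R$. Condition on all particles outside the zone
\[
Z=\{0<w_0\le R,\ \xi_0\le(R+1)h\}.
\]
At time $t\le\sigma$, reveal the particles in the part $\{\xi_0\le\xi^\pm_{w_0}(t)\}$ of $Z$. The others have not yet influenced the piston. Until the next new particle is found, the revealed region grows continuously, in a way determined by what is already known. By the strong Markov property of the Poisson process, applied at each discovery, the unrevealed part remains Poisson. So first collisions from the side $\pm$, marked by $w=w_0$, have compensator
\[
N\hat g\big(\tilde X(0)\pm\xi_w^\pm(s),c\mp w\big)\,\dot\xi_w^\pm(s)\,ds\,dw,
\]
and occur with relative speed $\dot\xi_w^\pm(s-)$.

It follows that, up to time $\sigma$, $N(\int L\,d\pi-J)$ is a martingale plus a term bounded by $C\eta N$. The martingale has jumps at most $12R^2$ and predictable quadratic variation at most $CN$, with $C$ independent of $\eta$. Bernstein's inequality \cite[Appendix B]{SW} states that a martingale starting from $0$, with jumps at most $b$ and predictable quadratic variation at most $V$, ever exceeds $y$ in absolute value with probability at most $2\exp(-y^2/(2V+2by))$. Hence, if $C\eta<\kappa_0/2$,
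\begin{equation}\label{eq:bernstein}
\mathbb Q(\mathcal E>\kappa_0)\le2e^{-c_1\kappa_0^2N},
\end{equation}
with $c_1>0$ independent of $\eta$, of $M$ and of the state of the piston.

The density of $\mathbb Q$ with respect to the gas part of $\Lambda_N$ is
\[
\exp\Big(N\int\log\hat g\,d\tilde\mu(0)-N\int_{\Omega\times\R}\hat g\,dz\Big).
\]
The function $\log(g(0)+\eta e^{-|z|^2})$ is continuous a.e. and is $O(\jb z^2)$. As $\delta(0)\to0$, the first integral therefore converges to a limit which is at least $\int g(0)\log g(0)$. The second is at most $\int g(0)+4\eta$. So for $\kappa$ small, depending on $\eta$, the density is at least $e^{N(H_0-5\eta)}$ on $\{\delta(0)\le\kappa\}$. On this set, and for $M\geq1$, the state of the piston ranges over an area at most $4\sqrt N$. Together with \eqref{eq:bernstein}, this gives
\[
\Lambda_N(E')\le8\sqrt N\,e^{-N(H_0-5\eta+c_1\kappa_0^2)}.
\]
Choose $\eta$ so small that also $5\eta<c_1\kappa_0^2/2$, and then $\kappa<c_1\kappa_0^2/2$ small enough for this $\eta$. The first property follows.
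\end{proof}

\begin{thebibliography}{99}

\bibitem{CCL} E. Caglioti, N. Chernov and J. L. Lebowitz, \emph{Stability of solutions of hydrodynamic equations describing the scaling limit of a massive piston in an ideal gas}, arXiv:cond-mat/0302345.

\bibitem{chernov} N. Chernov, \emph{On a slow drift of a massive piston in an ideal gas that remains at mechanical equilibrium}, arXiv:cond-mat/0303395.

\bibitem{CL} N. Chernov and J. L. Lebowitz, \emph{Dynamics of a massive piston in an ideal gas: oscillatory motion and approach to equilibrium}, J. Stat. Phys. 109 (2002), 507--527.

\bibitem{CLS1} N. Chernov, J. L. Lebowitz and Ya. Sinai, \emph{Scaling dynamics of a massive piston in a cube filled with ideal gas: exact results}, J. Stat. Phys. 109 (2002), 529--548.

\bibitem{CLS2} N. Chernov, J. L. Lebowitz and Ya. Sinai, \emph{Dynamics of a massive piston in an ideal gas}, Russian Math. Surveys 57 (2002), 1045--1125; arXiv:cond-mat/0301163.

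\bibitem{CLM} A. A. Contreras Hip, X. Lamy and E. Marconi, \emph{Generalized characteristics for finite entropy solutions of Burgers' equation}, arXiv preprint, 2021.

\bibitem{dafermos} C. M. Dafermos, \emph{Polygonal approximations of solutions of the initial value problem for a conservation law}, J. Math. Anal. Appl. 38 (1972), 33--41.

\bibitem{DGL} D. D\"urr, S. Goldstein and J. L. Lebowitz, \emph{A mechanical model of Brownian motion}, Comm. Math. Phys. 78 (1981), 507--530.

\bibitem{fermi} E. Fermi, \emph{On the origin of the cosmic radiation}, Phys. Rev. 75 (1949), 1169--1174.

\bibitem{holley} R. Holley, \emph{The motion of a heavy particle in an infinite one dimensional gas of hard spheres}, Z. Wahrsch. Verw. Gebiete 17 (1971), 181--219.

\bibitem{LPS} J. L. Lebowitz, J. Piasecki and Ya. Sinai, \emph{Scaling dynamics of a massive piston in an ideal gas}, in Hard Ball Systems and the Lorentz Gas, Encyclopaedia Math. Sci. 101, Springer, 2000, 217--227.

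\bibitem{orlicz} W. Orlicz, \emph{Zur Theorie der Differentialgleichung $y'=f(x,y)$}, Bull. Acad. Polon. Sci. S\'er. A (1932), 221--228.

\bibitem{SW} G. R. Shorack and J. A. Wellner, \emph{Empirical Processes with Applications to Statistics}, Wiley, 1986.

\bibitem{sinai} Ya. G. Sinai, \emph{Billiard trajectories in a polyhedral angle}, Russian Math. Surveys 33 (1978), no. 1, 219--220.

\bibitem{yau} H.-T. Yau, \emph{Relative entropy and hydrodynamics of Ginzburg--Landau models}, Lett. Math. Phys. 22 (1991), 63--80.

\end{thebibliography}
\end{document}
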